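\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{bthm}{Theorem}
\newtheorem{bcor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\def\RR{{\mathbb R}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\CC{{\mathbb C}}
\def\O{{\mathcal O}}
\def\Mg{\overline{M}_g}

\begin{document}

\title[Big divisors without birational Zariski decomposition]{Big divisors without birational Zariski decomposition on the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $g\geq 4$ we exhibit big divisors on $\Mg$, such as $13\lambda-\delta_2$, that have no Zariski decomposition on any birational model. We give a numerical criterion for this failure by studying asymptotic multiplicities along boundary strata of codimension three. In large genus the criterion applies to all but an exponentially small fraction of the divisors $a\lambda-\sum b_i\delta_i$ with $a>18$ and $0\leq b_i\leq 1$.
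\end{abstract}

\maketitle

\section{Introduction}

Let $g\geq 4$ and let $\Mg$ be the moduli space of stable curves of genus $g$. By Birkar, Cascini, Hacon and McKernan \cite[Cor.~1.1.2]{bchm}, the big klt adjoint divisors on $\Mg$, among them those of the Hassett--Keel program, acquire a Zariski decomposition after a birational modification. The modification is usually needed: Cacciola, Lopez and Viviani \cite[Cor.~3]{clv} proved that a big divisor with a Zariski decomposition on $\Mg$ itself satisfies the inequalities of Moriwaki \cite{mor} strictly. This leaves the question whether every big divisor on $\Mg$ has a Zariski decomposition on some birational model. We show that the answer is negative.

Let $D$ be a big $\RR$-Cartier $\RR$-divisor on a normal projective variety $X$. The \emph{asymptotic multiplicity} of $D$ along a divisorial valuation $v$ is
\[ \sigma_v(D)=\inf\{v(E) : E\geq 0 \text{ is $\RR$-Cartier and } E\equiv D\}. \]
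We say that $D$ has a \emph{birational Zariski decomposition} if there is a birational morphism $f:X'\to X$, with $X'$ smooth and projective, such that $f^*D-\sum_\Gamma\sigma_\Gamma(D)\Gamma$ is nef, where $\Gamma$ runs over the prime divisors of $X'$. For big divisors this is equivalent to asking for a decomposition in the sense of Cutkosky--Kawamata--Moriwaki on some birational model \cite[Rmk.~III.1.17]{nak}. The first big divisors without one were constructed by Nakayama \cite[Thm.~IV.2.10]{nak} on toric bundles over abelian varieties. Lesieutre \cite{les} found examples of a different kind, with irrational coefficients.

We denote by $\lambda,\delta_0,\ldots,\delta_{\lfloor g/2\rfloor}$ the usual divisor classes on the moduli stack. Our first result is

\begin{bthm}\label{one}
Let $g\geq 4$ and $a>12$. Then $a\lambda-\delta_2$ is a big divisor on $\Mg$ with no birational Zariski decomposition.
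\end{bthm}

The obstruction lies along certain boundary strata. Write $g-1=g_1+g_2+g_3$ with $g_l\geq 1$, and consider the curves made of a smooth component of genus one carrying three tails of genera $g_1,g_2,g_3$. Let $t_1,t_2,t_3$ be the smoothing parameters of the three nodes, in an \'etale chart of the stack. For $w\in\QQ_{>0}^3$ let $v_w$ be the monomial valuation with $v_w(t_l)=w_l$, and set $\sigma_w=\sigma_{v_w}$. Given an $\RR$-divisor
\begin{equation}\label{D}
D\equiv a\lambda-b_0\delta_0-\ldots-b_{\lfloor g/2\rfloor}\delta_{\lfloor g/2\rfloor},
\end{equation}
we put $b_{g-i}=b_i$ for $1\leq i\leq g/2$, and
\[ m=\tfrac12(b_{g_1+1}+b_{g_2+1}+b_{g_3+1}),\qquad m_l=m-b_{g_l+1}\quad (l=1,2,3). \]

\begin{bthm}\label{two}
Assume that
\begin{equation}\label{hyp}
m_l>\max\{0,b_{g_l}\}\ \text{ for } l=1,2,3,\qquad m>b_1,\qquad a>12\max\{m,b_0,\ldots,b_{\lfloor g/2\rfloor}\}.
\end{equation}
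Then $D$ is big, and
\begin{enumerate}[(i)]
\item $\sigma_w(D)\leq\sum_{l=1}^3 w_l(m_l-b_{g_l})$, with equality if and only if
\[ 8(w_1^2+w_2^2+w_3^2)\leq 3(w_1+w_2+w_3)^2; \]
\item $D$ has no birational Zariski decomposition.
\end{enumerate}
\end{bthm}

The conditions \eqref{hyp} are open. For $g\neq 5$ they hold, with $(g_1,g_2,g_3)=(1,1,g-3)$, whenever $b_2=1$, $b_1<\frac12$, $b_3<\frac12$ and $a\gg0$. The divisors of both theorems satisfy the strict Moriwaki inequalities, so the necessary condition of \cite{clv} is not sufficient even if birational modifications are allowed. As $g$ grows there are many partitions to choose from, and the failure becomes typical.

\begin{bcor}\label{most}
Let $g>120$ and $a>18$. For all $(b_0,\ldots,b_{\lfloor g/2\rfloor})$ in the unit cube, outside a set of Lebesgue measure at most $(1-4^{-6})^{g/30}$, the big divisor \eqref{D} has no birational Zariski decomposition.
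\end{bcor}

A big $\QQ$-divisor with finitely generated section ring has a birational Zariski decomposition. The converse is false already on surfaces, so the theorems say more than the following

\begin{bcor}\label{rings}
If $D$ is a $\QQ$-divisor as in Theorem \ref{one} or \ref{two}, then $\bigoplus_{k\geq0}H^0(\Mg,\lfloor kD\rfloor)$ is not finitely generated. In particular $\Mg$ is not a Mori dream space for $g\geq4$.
\end{bcor}

In the presence of marked points, the Mori dream property was disproved by Keel \cite[Cor.~3.1]{keel} for $g\geq3$, $n\geq1$, by Chen and Coskun \cite{cc} for $g=1$, $n\geq3$, by Mullane \cite{mul} for $g,n\geq2$, and by Castravet and Tevelev \cite{ct} for $g=0$, $n\gg0$ (see \cite{braun} for $n=7$). The results in positive genus rest on a nef divisor that is not semiample, or on an effective cone that is not polyhedral. Neither phenomenon excludes Zariski decompositions.

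The mechanism of the proofs is Nakayama's: the round nef cone of the square of an elliptic curve prevents $w\mapsto\sigma_w(D)$ from being piecewise linear. Failure of piecewise linearity is also what Botero, Burgos Gil, Holmes and de Jong \cite{bbhj} use for rings of Siegel--Jacobi forms. Our lower bound on $\sigma_w$ comes from translates of the elliptic curves in $\overline{M}_{1,3}$ considered in \cite{cc}. The upper bound requires global sections. We obtain them on a level cover, by combining positivity on one fibre of the Torelli map with a variant of the semigroup kappa divisors of Choi \cite[\S7]{choi}. The method says nothing about $g=3$, and we do not claim that \eqref{hyp} is necessary.

We work over the complex numbers.

\section{Generalities on asymptotic multiplicities}

We use the following standard facts, for which see \cite[\S III.1]{nak} and \cite{elmnp}. The function $\sigma_v$ is homogeneous and continuous on the big cone, vanishes on nef and big classes, and is unchanged by birational pull-back. If $D$ is big and Cartier, then $\sigma_v(D)$ is the infimum of $v(E)/k$ over $k\geq1$ and $E\in|kD|$. The next two lemmas are also known (compare \cite[\S III.5]{nak}), and we give their short proofs.

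\begin{lemma}\label{finite}
Let $\rho:Y\to X$ be a finite surjective morphism of normal projective varieties and let $D$ be a big $\RR$-Cartier $\RR$-divisor on $X$. Let $v$ be a divisorial valuation of $\CC(Y)$, and denote its restriction to $\CC(X)$ by the same letter. Then $\sigma_v(\rho^*D)=\sigma_v(D)$.
\end{lemma}

\begin{proof}
The inequality $\leq$ is clear. For the other one we may assume, by continuity, that $D$ is Cartier. Choose a basis $\phi_1,\ldots,\phi_r$ of $\CC(Y)$ over $\CC(X)$ and an effective Cartier divisor $H$ on $X$ with $\rho_*\O_Y\subseteq\bigoplus_j\O_X(H)\phi_j$. Any nonzero $s\in H^0(Y,k\rho^*D)$ can be written as $\sum s_j\phi_j$ with $s_j\in H^0(X,kD+H)$. Therefore
\[ v(\operatorname{div}(s)+k\rho^*D)\geq k\,\sigma_v(D+\tfrac1kH)-v(H)+\min_j v(\phi_j). \]
We apply this to the powers of $s$ and pass to the limit.
\end{proof}

We call a function on $\QQ_{>0}^3$ \emph{piecewise linear} if the positive orthant is covered by finitely many three-dimensional polyhedral cones on each of which the function is given by a real linear form.

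\begin{lemma}\label{pl}
If a big $\RR$-divisor $D$ on $\Mg$ has a birational Zariski decomposition, then $w\mapsto\sigma_w(D)$ is piecewise linear.
\end{lemma}

\begin{proof}
Write $f^*D=P+N$, with $N=\sum\sigma_\Gamma(D)\Gamma$ and $P$ nef. Every effective divisor numerically equivalent to $f^*D$ is $\geq N$. Hence $P$ is big and $\sigma_v(D)=\sigma_v(P)+v(N)=v(N)$ for all $v$.

Now $N$ is a real linear combination of Cartier divisors $N_j$ such that $\O(-N_j)$ is $f$-globally generated. For these, $v(N_j)$ is the value of $v$ on the fractional ideal $f_*\O(-N_j)$. All the $v_w$ have the same centre on $\Mg$, so $v_w(N_j)$ is the minimum of $v_w$ on a fixed finite set of rational functions. Finally, for a regular function $\phi$ on the chart, $v_w(\phi)$ is the minimum of finitely many linear forms in $w$.
\end{proof}

\section{Divisors on the level three cover}

Let $\rho:Y_g\to\Mg$ be the normalization of $\Mg$ in the moduli space of smooth curves $C$ with a symplectic isomorphism between $H^1(C,\ZZ/3)$ and $V=(\ZZ/3)^{2g}$. It has finite quotient singularities, so it is $\QQ$-factorial. Over the curves of compact type it is the coarse space of a stack $\mathcal Y$ that is \'etale over the moduli stack of such curves. We keep the names $\lambda$, $\delta=\sum\delta_i$ and $\kappa=12\lambda-\delta$ for the pull-backs to $Y_g$. The class $\kappa$ is ample \cite{cor}. The class $\lambda$ is nef and big, and is the pull-back of an ample class under the Torelli morphism $\tau$ from $Y_g$ to the Satake compactification of level three.

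Fix a decomposition $V=V_0\oplus\ldots\oplus V_r$ into nonzero orthogonal symplectic subspaces, and write $V_S=\bigoplus_{i\in S}V_i$. A separating node induces an orthogonal splitting of $V$. For a nonempty proper subset $S\subset\{0,\ldots,r\}$, let $\Gamma_S=\Gamma_{S^c}$ be the part of the effective divisor $\delta$ on $Y_g$ whose nodes induce the splitting $V_S\oplus V_{S^c}$. Distinct separating nodes of a stable curve induce distinct splittings, because the subcurve between them has positive genus. So $\Gamma_S$ is locally cut out by the smoothing parameter of a single node.

The next lemma and its proof adapt \cite[\S7]{choi} to $Y_g$.

\begin{lemma}\label{nef}
Let $g\geq2$. For every proper subset $I\subset\{0,\ldots,r\}$, the divisor
\[ P_I=\kappa+\sum_{\emptyset\neq S\subseteq I}\Gamma_S \]
is nef on $Y_g$.
\end{lemma}

\begin{proof}
We use induction on $g$. As $\kappa$ is ample, it suffices to show that $P_I$ is nef on the normalization $T$ of any component of any $\Gamma_S$ with $S\subseteq I$.

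Cutting along the node gives two one-pointed curves, of genera $g'$ and $g''$, with level structures in $V_S$ and $V_{S^c}$. On $T$ we have
\[ \kappa+\Gamma_S=(\kappa_1'-\psi')+(\kappa_1''-\psi''). \]
The class $\kappa_1-\psi$ is zero on $\overline{M}_{1,1}$, and on $\overline{M}_{h,1}$ with $h\geq2$ it is the pull-back of $\kappa$ from $\overline{M}_h$. Forgetting the marked points gives morphisms $p':T\to Y_{g'}$ and $p'':T\to Y_{g''}$. Here a side of genus one is omitted, since it contributes nothing below.

A second divisor $\Gamma_{S'}$ with $S'\subseteq I$ can meet $\Gamma_S$ only if $S'$ is contained in $S$, contains $S$, or is disjoint from $S$. Fix $i_0\in S$. Comparing at the general points of the boundary divisors of $T$, we find
\begin{align*}
p'^*\Gamma_U&=(\Gamma_U+\Gamma_{S\setminus U})|_T &&\text{for }\emptyset\neq U\subseteq S\setminus\{i_0\},\\
p''^*\Gamma_U&=(\Gamma_U+\Gamma_{S\cup U})|_T &&\text{for }\emptyset\neq U\subseteq I\setminus S,
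\end{align*}
the two terms recording the side on which the forgotten point lies. Thus
\[ P_I|_T=p'^*P_{S\setminus\{i_0\}}+p''^*P_{I\setminus S}, \]
which is nef by induction.
\end{proof}

From now on $r=3$, $g_0=1$ and $\dim V_i=2g_i$, with $g_1,g_2,g_3$ as in the introduction. There are seven divisors $\Gamma_S$, namely $\Gamma_0,\ldots,\Gamma_3$ and $\Gamma_{01},\Gamma_{02},\Gamma_{03}$. We denote their sum by $\Gamma$, and we let $R=\delta-\Gamma$ be the rest of the boundary.

Fix $D$ as in \eqref{D}. For distinct $i,k\in\{0,\ldots,3\}$ put $\beta_i=b_{g_i}$ and $y_{ik}=b_{g_i+g_k}$, so that complementary pairs have the same $y$. For $x=(x_0,\ldots,x_3)\in\RR^4$ set
\[ L(x)=-\sum_{i=0}^3x_i\Gamma_i-\sum_{l=1}^3y_{0l}\Gamma_{0l}. \]
Then
\begin{equation}\label{pullD}
\rho^*D\equiv a\lambda+L(\beta)-R_D,
\end{equation}
where $R_D$ is supported on $R$ and $R_D\leq(\max_ib_i)R$. We also set $c_{ik}=x_i+x_k-y_{ik}$, and for $j=0,\ldots,3$ we define a quadratic form in the three variables $z_i$, $i\neq j$, by
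\[ q_{j,x}(z)=\sum_{i<k,\ i,k\neq j}c_{ik}(z_i-z_k)^2. \]
Note that $q_{0,x}$ does not involve $x_0$. We call $x$ \emph{balanced} if $\sum x_i=y_{01}+y_{02}+y_{03}$.

Choose smooth curves $C_i$ of genus $g_i$ with level structures in $V_i$, and let $F$ be the fibre of $\tau$ over $\prod JC_i$. By the Torelli theorem and the uniqueness of the decomposition of a principally polarized abelian variety, $F$ consists of curves of compact type whose components of positive genus are the $C_i$, with $H^1(C_i,\ZZ/3)$ identified with $V_i$. In particular $F$ is disjoint from $R$, and $-\Gamma|_F\equiv\kappa|_F$ is ample.

On $C_j^3$ we index the coordinates $p_i$ by $i\neq j$. Let $K_i$ be the pull-back of the canonical class of the $i$-th factor, let $\Delta_{ik}$ be the diagonal $p_i=p_k$, and let $\Theta_{ik}=\Delta_{ik}+\frac12(K_i+K_k)$. Numerically, $\Theta_{ik}$ is the pull-back of the theta divisor under the map $p_i-p_k:C_j^3\to JC_j$.

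\begin{lemma}\label{fibre}
Let $x$ be balanced, and consider on $C_j^3$ the class
\[ N_j(x)=\sum_{i<k,\ i,k\neq j}c_{ik}\Theta_{ik}+\frac12\sum_{i\neq j}c_{ij}K_i. \]
\begin{enumerate}[(i)]
\item If $N_j(x)$ is nef for $j=0,\ldots,3$, then $L(x)|_F$ is nef.
\item If $q_{j,x}$ is positive semidefinite, and either $g_j=1$ or $c_{ij}\geq0$ for all $i\neq j$, then $N_j(x)$ is nef.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\{i,j,k,u\}=\{0,\ldots,3\}$. Since $x$ is balanced, $c_{ij}+c_{ik}+c_{iu}=2x_i$. Therefore
\[ N_j(x)=\sum_{i\neq j}x_iK_i+\sum_{i<k,\ i,k\neq j}c_{ik}\Delta_{ik}. \]

The dual tree of a curve in $F$ can be divided into four subtrees, each containing one vertex of positive genus. So $F$ is covered by the images of finitely many gluing maps $\prod_jC_j[n_j]\to F$. Each is attached to a tree with vertices $0,\ldots,3$ and valences $n_j$, and $C_j[n]$ is the Fulton--MacPherson space of $n$ points on $C_j$. If $e_S$ denotes the divisor where the points in $S$ bubble off, the cotangent classes on $C_j[n]$ are $\psi_i=K_i+\sum_{S\ni i}e_S$. The pull-back of $L(x)$ is a sum of classes coming from the factors, which we now compute.

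If $n_j=3$, the class is
\[ x_i\psi_i+x_k\psi_k+x_u\psi_u-y_{ik}e_{ik}-y_{iu}e_{iu}-y_{ku}e_{ku}-x_je_{iku}. \]
After expanding the $\psi$ classes, the coefficient of $e_{ik}$ is $c_{ik}$, and that of $e_{iku}$ is $x_i+x_k+x_u-x_j=c_{ik}+c_{iu}+c_{ku}$. As $\Delta_{ik}$ pulls back to $e_{ik}+e_{iku}$, this class is the pull-back of $N_j(x)$.

If $n_j=2$, with the vertex $u$ on one side and $i,k$ on the other, the class on $C_j^2$ is
\[ x_uK'+y_{ik}K''+(x_u+y_{ik}-x_j)\Delta. \]
This is the restriction of $N_j(x)$ to $\Delta_{ik}$.

If $n_j=1$, the class is $x_jK_{C_j}$, which is the restriction of $N_j(x)$ to the small diagonal. In all cases the class is nef.

(ii) For integers $n_i$ with sum zero, the theorem of the cube shows that the pull-back of the theta divisor under $\sum n_ip_i$ has class $-\sum_{i<k}n_in_k\Theta_{ik}$. So this class is nef, also for real $n_i$ with sum zero. A positive semidefinite $q_{j,x}$ is a sum of forms
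\[ \Big(\sum n_iz_i\Big)^2=-\sum_{i<k}n_in_k(z_i-z_k)^2,\qquad \sum n_i=0. \]
Hence $\sum c_{ik}\Theta_{ik}$ is nef. The remaining terms of $N_j(x)$ are nef, or zero if $g_j=1$.
\end{proof}

Take a point of $F$ where $C_1,C_2,C_3$ are attached to three distinct points of $C_0$, and let $\mathcal Z\subset\mathcal Y$ be the component of $\Gamma_1\cap\Gamma_2\cap\Gamma_3$ through it. The three divisors are smooth and transversal along $\mathcal Z$, so they define a monomial valuation of $\CC(Y_g)$ extending $v_w$. We denote it again by $v_w$. It has value $w_l$ on $\Gamma_l$ for $l=1,2,3$, it vanishes on all other boundary divisors, and its centre meets $F$. By Lemma \ref{finite} we can compute $\sigma_w(D)$ on $Y_g$. For $x\in\RR^4$ we write
\[ \langle w,x\rangle=w_1x_1+w_2x_2+w_3x_3. \]

\begin{prop}\label{lower}
If $D$ is big, then
\[ \sigma_w(D)\geq\inf\{\langle w,x-\beta\rangle : q_{0,x}\text{ is positive semidefinite}\}. \]
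\end{prop}

\begin{proof}
Let $s$ be a nonzero section of a line bundle $\mathcal L$ on $\mathcal Y$. Expand it along $\mathcal Z$ in the parameters $t_1,t_2,t_3$, and choose a monomial $t^\alpha$ that occurs and has $v_w(t^\alpha)=v_w(s)$. No proper divisor of $t^\alpha$ occurs, because all $w_l>0$. The coefficient of $t^\alpha$ is therefore a well-defined nonzero section of $\mathcal L(-\sum\alpha_l\Gamma_l)|_{\mathcal Z}$.

Let $E\equiv\rho^*D$ be effective. Applying this to Cartier multiples of its components, we get $\alpha\in\RR^3$ such that $v_w(E)=\sum w_l\alpha_l$ and $(E-\sum\alpha_l\Gamma_l)|_{\mathcal Z}$ is $\RR$-linearly equivalent to an effective divisor. Set $x=\beta+(0,\alpha)$, so that $v_w(E)=\langle w,x-\beta\rangle$.

Let $z\in\ZZ^3$. Take a general point of $\mathcal Z$, with middle elliptic curve $C$ and attaching points $p_1,p_2,p_3$. Keep the tails fixed and move the attaching points to $p_l+z_lt$, with $t\in C$. This gives a complete curve in $\mathcal Z$ through the chosen point. The $i$-th and $k$-th points collide $(z_i-z_k)^2$ times, and the three points never collide at once. So $\lambda$, $R_D$ and $\Gamma_0$ have degree zero on this curve. For $\{i,k,l\}=\{1,2,3\}$, the degree of $\Gamma_{0l}=\Gamma_{ik}$ is $(z_i-z_k)^2$, and the degree of $-\Gamma_l$ is $(z_l-z_i)^2+(z_l-z_k)^2$. By \eqref{pullD}, the degree of $E-\sum\alpha_l\Gamma_l$ is then $q_{0,x}(z)$, which must be nonnegative. Thus $q_{0,x}$ is positive semidefinite.
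\end{proof}

In the next statement, inequalities between vectors are meant coordinatewise.

\begin{prop}\label{upper}
Let $\mu\geq\max_ib_i$ and $a>12\mu$. Let $x^*\geq\beta$ be such that
\[ P=12\mu\lambda+L(x^*)-\mu R \]
is nef on $Y_g$. Then $D$ is big and $\sigma_w(D)\leq\langle w,x^*-\beta\rangle$. The inequality is strict if there is $x\geq\beta$ such that $L(x)|_F$ is nef and $\langle w,x\rangle<\langle w,x^*\rangle$.
\end{prop}

\begin{proof}
By \eqref{pullD},
\[ \rho^*D\equiv\big(P+(a-12\mu)\lambda\big)+\sum_{i=0}^3(x_i^*-\beta_i)\Gamma_i+(\mu R-R_D). \]
The first summand is nef and big, and the others are effective. This proves the first assertion.

Now let $x$ be as in the statement, and choose $\eta>0$ so small that $x'=x+(\eta,\eta,\eta,\eta)$ still has $\langle w,x'\rangle<\langle w,x^*\rangle$. The divisor
\[ G=12\mu\lambda+L(x)-\eta\Gamma-\mu R \]
is ample on $F$. We claim that, for some $n>0$, the class $G+n\lambda$ is represented by an effective divisor $E$ with $v_w(E)=0$. Indeed, $G$ is a positive combination of Cartier divisors $G'$ that are ample on $F$, hence $\tau$-ample over a neighbourhood of $\tau(F)$. For $k\gg0$ the map $\tau^*\tau_*\O(kG')\to\O(kG')$ is surjective along $F$. A twist of $\tau_*\O(kG')$ by an ample line bundle is globally generated. So $kG'$ plus a suitable multiple of $\lambda$ has no base points on $F$. As the centre of $v_w$ meets $F$, the claim follows.

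For $0<t<1$ put $x^t=(1-t)x^*+tx'\geq\beta$. Then
\begin{multline*}
\rho^*D\equiv\big((1-t)P+(a-12\mu-tn)\lambda\big)+tE\\
+\sum_{i=0}^3(x^t_i-\beta_i)\Gamma_i+t\eta\sum_{l=1}^3\Gamma_{0l}+(\mu R-R_D).
\end{multline*}
For $t$ small the first summand is nef and big. Hence
\[ \sigma_w(D)\leq\langle w,x^t-\beta\rangle<\langle w,x^*-\beta\rangle. \qedhere \]
\end{proof}

\section{Proofs of the main results}

For $z\in\RR^3$ let $W(z)\in\RR^3$ be the vector with coordinates $W(z)_l=\sum_{i\neq l}(z_l-z_i)^2$. Then
\begin{equation}\label{qW}
q_{0,x}(z)=\langle W(z),x\rangle-\sum_{1\leq i<k\leq3}y_{ik}(z_i-z_k)^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{one}]
Let $D=a\lambda-\delta_2$ and $(g_1,g_2,g_3)=(1,1,g-3)$. All the $y_{ik}$ are equal to $1$, and $\beta=(0,0,0,\beta_3)$, where $\beta_3=1$ if $g=5$ and $\beta_3=0$ otherwise. Take $\mu=1$ and $x^*=(1,1,0,1)$. The divisor $12\lambda+L(x^*)-R=\kappa+\Gamma_2$ is nef by Lemma \ref{nef}. So Proposition \ref{upper} applies, and $D$ is big.

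For small rational $\varepsilon>0$ set $w(\varepsilon)=(1+2\varepsilon,\,2,\,1-2\varepsilon)$ and
\[ \Phi(\varepsilon)=\sigma_{w(\varepsilon)}(D)-\langle w(\varepsilon),x^*-\beta\rangle=\sigma_{w(\varepsilon)}(D)-2+(1-2\varepsilon)\beta_3. \]
We will show that, for some constant $c$,
\begin{equation}\label{squeeze}
-c\varepsilon^2\leq\Phi(\varepsilon)<0.
\end{equation}
No affine function satisfies \eqref{squeeze} for all small $\varepsilon>0$. Thus $w\mapsto\sigma_w(D)$ is not piecewise linear, and the theorem follows from Lemma \ref{pl}.

For the first inequality take $z=(-\varepsilon,1,\varepsilon)$. Then
\[ W(z)=w(\varepsilon)+\varepsilon^2(5,2,5)\leq(1+6\varepsilon^2)\,w(\varepsilon). \]
The value of $v_w$ on an effective divisor is homogeneous and nondecreasing in $w$. By Proposition \ref{lower} and \eqref{qW} we get
\[ (1+6\varepsilon^2)\,\sigma_{w(\varepsilon)}(D)\geq\sigma_{W(z)}(D)\geq2+6\varepsilon^2-(1-2\varepsilon+5\varepsilon^2)\beta_3, \]
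which gives $\Phi(\varepsilon)\geq-c\varepsilon^2$.

For the second inequality fix $\varepsilon$, let $t>0$ be small, and consider the balanced vector
\[ x=(2-u,\,x_1,\,x_2,\,1),\qquad x_1=1-(2-\varepsilon)t,\quad x_2=t,\quad u=x_1+x_2. \]
We have $x\geq\beta$ and
\[ c_{12}=u-1,\quad c_{13}=x_1,\quad c_{23}=x_2,\quad c_{01}=1-x_2,\quad c_{02}=1-x_1,\quad c_{03}=2-u. \]
All of these are positive except $c_{12}$. Therefore $q_{1,x}$ and $q_{2,x}$ are positive semidefinite. So are $q_{0,x}$ and $q_{3,x}$: viewed as binary forms in the differences of the variables, they take positive values and have determinants
\begin{align*}
c_{12}(c_{13}+c_{23})+c_{13}c_{23}&=x_1x_2-u(1-u)=\varepsilon t+O(t^2)>0,\\
c_{12}(c_{01}+c_{02})+c_{01}c_{02}&=x_1x_2-(1-u)^2=t+O(t^2)>0.
\end{align*}
Since $g_0=g_1=g_2=1$ and $c_{i3}>0$ for all $i\neq3$, Lemma \ref{fibre} shows that $L(x)|_F$ is nef. Finally,
\[ \langle w(\varepsilon),x-x^*\rangle=t(2\varepsilon^2-3\varepsilon)<0, \]
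so $\Phi(\varepsilon)<0$ by Proposition \ref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Let $\mu=\max\{m,b_0,\ldots,b_{\lfloor g/2\rfloor}\}$ and $x^*=(m,m_1,m_2,m_3)$. Note that $m_1+m_2+m_3=m$, and that $m_i+m_k=y_{0l}$ for $\{i,k,l\}=\{1,2,3\}$. Hence $x^*$ is balanced, and
\[ 12\mu\lambda+L(x^*)-\mu R=m_1P_{\{2,3\}}+m_2P_{\{1,3\}}+m_3P_{\{1,2\}}+(\mu-m)P_{\{1,2,3\}}. \]
This divisor is nef by Lemma \ref{nef}. By \eqref{hyp} we have $x_i^*>\beta_i$ for all $i$. So Proposition \ref{upper} gives the bigness of $D$ and the inequality in (i).

At $x^*$ we have $c_{0l}=2m_l$ and $c_{ik}=0$ for $i,k,l\geq1$. In particular $q_{0,x^*}=0$, and \eqref{qW} becomes
\[ q_{0,x}(z)=\langle W(z),x-x^*\rangle. \]
The vectors $W(z)$ fill the boundary of the circular cone
\[ \mathcal K=\{w\in\RR^3 : 8(w_1^2+w_2^2+w_3^2)\leq3(w_1+w_2+w_3)^2,\ w_1+w_2+w_3\geq0\}, \]
whose nonzero points have positive coordinates. Thus $q_{0,x}$ is positive semidefinite if and only if $\langle w,x-x^*\rangle\geq0$ for all $w\in\mathcal K$. By Proposition \ref{lower}, equality holds in (i) when $w\in\mathcal K$.

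Suppose that $w\notin\mathcal K$. By convex duality there are $x$, arbitrarily close to $x^*$, with $q_{0,x}$ positive semidefinite and $\langle w,x-x^*\rangle<0$. Neither condition involves $x_0$, so we may take $x$ balanced. If $x$ is close enough to $x^*$, then $x\geq\beta$, and we claim that all the classes $N_j(x)$ are nef.

For $j=0$ this is Lemma \ref{fibre}(ii). Let $\{i,j,k\}=\{1,2,3\}$. If $g_j=1$, the form
\[ q_{j,x^*}=2m_i(z_0-z_i)^2+2m_k(z_0-z_k)^2 \]
is positive definite in the differences of the variables. The same is then true of $q_{j,x}$, and Lemma \ref{fibre}(ii) applies again. If $g_j\geq2$, the class
\[ N_j(x^*)=2m_i\Theta_{0i}+2m_k\Theta_{0k}+m_jK_0 \]
is the pull-back of an ample class under the closed embedding
\[ (p_i-p_0,\,p_k-p_0,\,p_0):C_j^3\to JC_j\times JC_j\times C_j. \]
So it is ample, and so is $N_j(x)$. This proves the claim.

By Lemma \ref{fibre}(i), $L(x)|_F$ is nef. By Proposition \ref{upper} the inequality in (i) is strict, which completes the proof of (i).

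Assume now that $D$ has a birational Zariski decomposition. By Lemma \ref{pl}, the function $\sigma_w(D)-\langle w,x^*-\beta\rangle$ is linear on each of finitely many polyhedral cones covering the positive orthant. Their walls contain only finitely many boundary rays of $\mathcal K$, so one of the cones has a boundary ray of $\mathcal K$ in its interior. By (i), the corresponding linear form vanishes on a nonempty open set but is not identically zero. This contradiction proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{most}]
These divisors are big, since $D-\kappa$ is a nonnegative combination of $\lambda$ and the boundary classes. For each integer $t$ with $0\leq t<g/30$ consider the partition
\[ g_1=\lfloor g/4\rfloor-4t,\qquad g_2=\lfloor g/3\rfloor+2t,\qquad g_3=g-1-g_1-g_2. \]
As $g>120$, the indices $g_l$ and $g_l+1$ obtained for all $l$ and $t$ are distinct and lie in $[2,g/2]$.

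Suppose that, for some $t$, we have $b_{g_l}<\frac14$ and $b_{g_l+1}>\frac34$ for $l=1,2,3$. Then $m_l>\frac14$ and $\frac98<m\leq\frac32$, so \eqref{hyp} holds and Theorem \ref{two} applies. These events, one for each $t$, are independent and each has probability $4^{-6}$. There are at least $g/30$ of them, and the bound follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rings}]
If the ring were finitely generated, then for some $k$ the section ring of $kD$ would be generated in degree one. On a resolution of the base ideal of $|kD|$, the moving and fixed parts would give a Zariski decomposition of the pull-back of $kD$, contrary to the theorems. On a Mori dream space all section rings are finitely generated \cite{hk}, so the divisor $13\lambda-\delta_2$ gives the last assertion.
\end{proof}

\end{document}
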